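\documentclass[a4paper,12pt]{article}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Roman{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\overline{B}}
\newcommand{\cH}{\mathcal{H}}

\title{\bfseries On four-dimensional bicombable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
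We prove that a topological $4$-manifold with a complete metric admitting a conical geodesic bicombing is homeomorphic to $\R^4$, and that all of its metric spheres are homeomorphic to $S^3$. This answers Gromov's question on non-positively curved topological manifolds for bicombable spaces, in particular for injective metric spaces. In dimension four the answer was previously known for CAT(0) spaces and for Busemann spaces, which form subclasses of this class.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

By the Cartan--Hadamard Theorem, a complete simply connected Riemannian manifold of non-positive curvature is homeomorphic to a Euclidean space. Gromov \cite{Gro81} asked whether this remains true for topological manifolds that are non-positively curved only in a metric sense. In dimension three it does for all uniquely geodesic spaces, by a theorem of Rolfsen \cite{Rol68}. In each dimension at least five it fails already for CAT(0) spaces, as shown by Davis and Januszkiewicz \cite{DJ91}. Dimension four took much longer. After a partial result of P.~Thurston \cite{Thu96}, the CAT(0) case was settled by Lytchak, Nagano and Stadler \cite{LNS24}, and the case of Busemann spaces by Fujioka and Gu \cite{FG25}.

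All of these results concern spaces with unique geodesics. A more general form of non-positive curvature, now widely used in geometric group theory, constrains only one chosen geodesic $\sigma_{xy}\colon[0,1]\to X$ for each pair of points $x,y$. Such a choice is a \emph{conical bicombing} if
\begin{equation}\label{eq:conical}
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\leq(1-t)\,d(x,x')+t\,d(y,y')
\end{equation}
for all $x,y,x',y'$ and $t$; see \cite{DL15}. Besides CAT(0) and Busemann spaces, conical bicombings exist on all normed spaces and on all injective metric spaces \cite[Proposition 3.8]{Lan13}. An injective space is uniquely geodesic only if it is a tree, so the theorems above say nothing about injective $3$- and $4$-manifolds. To our knowledge, Gromov's question has remained open for them. Our first result answers it for all conical bicombings.

\begin{introtheorem}[Theorem \ref{t:euclid}]\label{t:euclidintro}
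Let $M$ be a complete metric space that admits a conical bicombing. If $M$ is a topological manifold of dimension $n\leq4$, then $M$ is homeomorphic to $\R^n$.
\end{introtheorem}

The bound on $n$ is optimal by \cite{DJ91}. We record the consequences for injective metrics.

\begin{introcorollary}\label{c:injective}
\begin{enumerate}[(i)]
\item An injective metric space that is a manifold of dimension $n\leq4$ is homeomorphic to $\R^n$.
\item If a closed connected $4$-manifold has a locally injective length metric, then its universal cover is homeomorphic to $\R^4$.
\end{enumerate}
\end{introcorollary}

\begin{proof}
Injective spaces are complete and admit conical bicombings, which gives (i). A complete, locally compact, simply connected, locally injective length space of locally finite combinatorial dimension is injective \cite[Theorem 1.2]{Mie17}. The universal cover in (ii) is such a space, since an injective neighbourhood contains the injective hulls of its finite subsets and has dimension $4$. Thus (ii) follows from (i).
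\end{proof}

For example, Davis \cite{Dav83} used right-angled Coxeter groups to construct closed aspherical $4$-manifolds that are not covered by $\R^4$. They carry no locally injective length metric, although their fundamental groups are Helly groups and so act geometrically on injective spaces \cite{CCGHO25}.

\medskip
Our second result describes the metric spheres, and the boundary $\partial_\sigma M$ of Descombes and Lang \cite{DL15}. For CAT(0) spaces it is contained in \cite{LNS24}. See Definition \ref{d:bicombing} for the terminology.

\begin{introtheorem}[Theorem \ref{t:spheres}]\label{t:spheresintro}
Let $M$ be a $4$-manifold with a complete metric that admits a conical bicombing $\sigma$. Then every metric sphere of positive radius in $M$ is homeomorphic to $S^3$. If $\sigma$ is consistent and reversible, then $\partial_\sigma M$ is homeomorphic to $S^3$ as well.
\end{introtheorem}

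The proofs in \cite{LNS24,FG25} rest on the theory of strainer maps. We do not need that theory, and so we also obtain a short proof of Theorem \ref{t:euclidintro} in the known cases. Let $C$ be a closed ball and $x$ a point of its boundary. We show that spheres concentric with $C$ and passing close to $x$ meet small spheres around $x$ in topological $2$-spheres. These $2$-spheres sweep out a simply connected wall that divides a punctured ball around $x$ in two. By the van Kampen Theorem, the complement of $C$ is simply connected near $x$. It follows that the fundamental group of the complement cannot become smaller as $C$ shrinks to a point. Hence $M$ is simply connected at infinity, and Freedman's theorem applies.

Several ingredients have predecessors. Cutting a metric sphere by other spheres, and recognising the pieces homologically, goes back to \cite{Thu96}; see also \cite{Mit90}. Lemma \ref{l:outward} is our substitute for the fact, due to Lytchak and Nagano \cite{LN19} and adapted to Busemann spaces in \cite{FG25}, that a point strains all points sufficiently close to it. The passage from local to global in Section \ref{s:infinity} is modelled on the non-characteristic deformation lemma \cite[Section 2.7]{KS90}. We reach arbitrary conical bicombings by means of a theorem of Basso \cite{Bas24}.

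\bigskip
\textbf{Organisation of the paper.}
Section \ref{s:prelim} fixes the notation and states the main results that we quote. Section \ref{s:geod} contains the metric part of the argument. In Section \ref{s:slices} we study intersections of two spheres. Theorem \ref{t:euclidintro} is proved in Section \ref{s:infinity}, and Theorem \ref{t:spheresintro} in Section \ref{s:spheres}. Section \ref{s:open} lists some questions that we leave open.

\section{Preliminaries}\label{s:prelim}

We write $B(x,r)$, $\cB(x,r)$ and $S(x,r)$ for the open ball, the closed ball and the sphere of radius $r$ around $x$. Manifolds have no boundary. Simply connected spaces are non-empty and connected by definition.

\bigskip
\textbf{Geodesic bicombings.}

\begin{definition}\label{d:bicombing}
A \emph{bicombing} $\sigma$ on a metric space $X$ assigns to all $x,y\in X$ a constant speed geodesic $\sigma_{xy}\colon[0,1]\to X$ from $x$ to $y$. We denote its image by $[x,y]$. The bicombing is \emph{conical} if \eqref{eq:conical} holds, \emph{reversible} if $[x,y]=[y,x]$, and \emph{consistent} if $[\sigma_{xy}(s),\sigma_{xy}(t)]\subseteq[x,y]$ whenever $s\leq t$.

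By a \emph{$\sigma$-geodesic} we mean a unit speed parametrisation of some $[x,y]$. We call $\sigma$ \emph{good} if it is consistent and reversible, and
\begin{enumerate}
\item[(S)] $t\mapsto d(z,\gamma(t))$ is convex for every point $z$ and every $\sigma$-geodesic $\gamma$;
\item[(C)] $t\mapsto d(\gamma(t),\gamma'(t))$ is convex for all $\sigma$-geodesics $\gamma,\gamma'$ with a common domain.
\end{enumerate}
\end{definition}

A consistent, reversible, conical bicombing is good, as one sees by applying \eqref{eq:conical} to subsegments. In general we use the following theorem. In \cite{Bas24}, geodesics satisfying (S) are called straight, and reversibility is a part of consistency.

\begin{theorem}[{\cite[Theorem 1.4]{Bas24}}]\label{t:basso}
Every proper metric space that admits a conical bicombing admits a good bicombing.
\end{theorem}

Let $\sigma$ be good. For $q,z\in X$ and $t\geq0$ let $\phi^q_t(z)$ be the point of $[z,q]$ at distance $\min(t,d(z,q))$ from $z$. It is $1$-Lipschitz in $t$, and also in $z$. Indeed, let $\ell=d(z,q)\leq d(z',q)$. The distance between $\phi_t^q(z)$ and $\phi_t^q(z')$ is at most $d(z,z')$ for $t=0$ and for $t\geq\ell$, and it is convex on $[0,\ell]$ by (C).

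Consequently, if a set contains $q$, and contains $[z,q]$ for each of its points $z$, then it is contractible. By (S) this applies to every non-empty intersection of open or closed balls.

\bigskip
\textbf{Homology.}
Unless stated otherwise, $H_*$ denotes the Borel--Moore homology with coefficients in $\Z$; see \cite[Chapter V]{Bre97}. We apply it only to locally closed subsets of manifolds, and we need the following properties.
\begin{enumerate}[(H1)]
\item There are restriction maps to open subsets. For $F$ closed in $A$ there is an exact sequence
\[
\cdots\to H_i(F)\to H_i(A)\to H_i(A\setminus F)\xrightarrow{\ \partial\ }H_{i-1}(F)\to\cdots,
\]
which is natural with respect to restrictions.
\item The groups $H_*(A\setminus F)$ form a homotopy invariant functor of compact pairs $(A,F)$. On finite polyhedra it agrees with the singular homology.
\item For an open subset $O$ of an oriented $n$-manifold we have $H_i(O)\cong H^{n-i}(O)$, naturally with respect to restrictions. The fundamental class $[O]$ corresponds to $1\in H^0(O)$.
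\item Suppose that $T$ is compact and $c\in H_2(T)$. Suppose that for each $y\in T$ the group $\varinjlim_{s\to0}H_i(T\cap B(y,s))$ vanishes for $i\neq2$, and is infinite cyclic and generated by the image of $c$ for $i=2$. Then $T$ is a closed surface, oriented by $c$.
\end{enumerate}
The last property is the classical theorem that second countable homology $2$-manifolds are manifolds \cite[Theorem V.16.32]{Bre97}.

\bigskip
\textbf{Maps with spherical fibres.}
We use special cases of two classical theorems.

\begin{theorem}[Smale \cite{Sma57}]\label{t:smale}
Let $W\to\Omega$ be a proper map between manifolds, all of whose fibres are homeomorphic to $S^2$. If $\Omega$ is simply connected, then so is $W$.
\end{theorem}

Call a map $\pi\colon Y\to P$ of metric spaces \emph{regular} if it is open, and for all $y\in Y$ and $s>0$ there is $s'\in(0,s)$ with the following property. For each fibre $T$ of $\pi$, any two points of $T\cap B(y,s')$ are joined by a path in $T\cap B(y,s)$, and every loop in $T\cap B(y,s')$ is null-homotopic in $T\cap B(y,s)$.

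\begin{theorem}[Dyer--Hamstrom \cite{DH58,HD58}]\label{t:dh}
A proper regular map from a locally compact metric space to an open interval, all of whose fibres are homeomorphic to $S^2$, is a trivial fibre bundle.
\end{theorem}

\section{Geodesics near a point}\label{s:geod}

In this section and the next one, $M$ is a manifold of dimension $n\geq1$ with a proper metric and a good bicombing $\sigma$. Being contractible, $M$ is orientable. We fix an orientation and a point $o\in M$, and put
\[
f:=d(o,\cdot\,),\qquad\delta:=1/100.
\]
The first lemma is proved as in the CAT(0) case.

\begin{lemma}\label{l:extend}
For all $x\neq y$ in $M$ the set $\{z:y\in[x,z]\}$ is unbounded.
\end{lemma}

\begin{proof}
This set is closed, by continuity of $\phi^x$. If it is bounded, then it contains a point $w\neq x$ farthest from $x$. By consistency, $w\notin[x,z]$ for all $z\neq w$. Hence both $M$ and $M\setminus\{w\}$ are contractible. This is impossible, as the local singular homology of a manifold at $w$ is non-zero.
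\end{proof}

Geodesics may branch, so we cannot move continuously away from a point $x$ by extending the geodesics that start at $x$. The next lemma shows that near $x$ we can instead move towards suitable other points, and that we can do so without leaving a ball around $o$.

\begin{lemma}\label{l:outward}
Let $x\neq o$, $r:=f(x)$ and $g:=d(x,\cdot\,)$. There exists $\epsilon_0\in(0,r/3]$ such that for every $y$ with
\[
0<g(y)\leq\epsilon_0\quad\text{and}\quad f(y)\leq r+\delta g(y)
\]
there are a point $q$ with $f(q)<r$ and an open neighbourhood $U\not\ni q$ of $y$ satisfying
\[
g(\phi_t^q(z))\geq g(z)+t/2\qquad\text{for all $z\in U$ and $0\leq t\leq d(z,q)$.}
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of $\sigma$-geodesics $\gamma\colon[0,1]\to M$ with $\gamma(0)=x$. We identify it with the compact space $S(x,1)$. By Lemma \ref{l:extend}, every point of $\cB(x,1)$ lies on an element of $\Gamma$. By (C) and (S), the quotients
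\[
\frac{d(\gamma(t),\gamma'(t))}{t}\qquad\text{and}\qquad\frac{f(\gamma(t))-r}{t}
\]
are non-decreasing in $t$. They are bounded, and the monotonicity of the first one shows that both are $1$-Lipschitz in each of the arguments $\gamma,\gamma'\in\Gamma$. Hence they converge uniformly as $t\to0$. We may therefore choose $\epsilon_0\leq\min(1,r)/3$ such that for all $\gamma,\gamma'\in\Gamma$ and $0<t\leq\epsilon_0$
\begin{align}
d(\gamma(2t),\gamma'(2t))&\leq2\,d(\gamma(t),\gamma'(t))+\delta t,\label{eq:cone1}\\
f(\gamma(2t))-r&\leq2\,(f(\gamma(t))-r)+\delta t.\label{eq:cone2}
\end{align}

Let $y$ be as in the statement, put $b:=g(y)$, and pick $\gamma\in\Gamma$ with $\gamma(b)=y$. By \eqref{eq:cone2} and the triangle inequality, $b\leq f(\gamma(2b))\leq r+3\delta b$. Define
\[
q:=\phi^o_{4\delta b}(\gamma(2b)),\qquad U:=B(y,\delta b).
\]
Then $f(q)<r$.

Take $z\in U$ and put $\ell:=d(z,q)$, so that $|\ell-b|\leq5\delta b$. Let $s:=b/10$. By Lemma~\ref{l:extend} there is a $\sigma$-geodesic $\zeta\colon[-s,\ell]\to M$ with $\zeta(0)=z$ and $\zeta(\ell)=q$. Pick $\gamma'\in\Gamma$ passing through $\zeta(-s)$, and put $m:=g(\zeta(-s))+s$. Since $m+\ell\leq3b\leq1$, the function
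\[
h(t):=d(\zeta(t),\gamma'(m+t))
\]
is defined on $[-s,\ell]$. It is convex by (C), and $h(-s)=0$. Therefore
\begin{equation}\label{eq:lower}
h(\ell)\geq\frac{\ell+s}{s}\,h(0)\geq10\,h(0).
\end{equation}

Now we bound $h(\ell)$ from above. Put $D:=h(0)+\delta b$. Then $|m-b|\leq d(y,\gamma'(m))\leq D$, so $d(\gamma(b),\gamma'(b))\leq2D$. Using \eqref{eq:cone1} we obtain
\begin{align*}
h(\ell)&\leq d(q,\gamma(2b))+d(\gamma(2b),\gamma'(2b))+|m+\ell-2b|\\
&\leq4\delta b+(4D+\delta b)+(D+5\delta b)=5\,h(0)+15\delta b.
\end{align*}
Together with \eqref{eq:lower} this gives $h(0)\leq3\delta b\leq s/2$. Hence
\[
g(\zeta(0))\geq m-h(0)\geq g(\zeta(-s))+s/2.
\]
The function $g\circ\zeta$ is convex by (S), so its slope on $[0,\ell]$ is at least $1/2$.
\end{proof}

\section{Intersections of two spheres}\label{s:slices}

Fix $x\neq o$, let $r$, $g$ and $\epsilon_0$ be as in Lemma \ref{l:outward}, and put
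\[
\epsilon:=\epsilon_0/4,\qquad P:=\{(a,b):0<b<\epsilon,\ r\leq a<r+\delta b\}.
\]
The aim of this section is the following proposition.

\begin{proposition}\label{p:slices}
Assume that $n=4$. Then the set $\{f=a,\,g=b\}$ is homeomorphic to $S^2$ for every $(a,b)\in P$, and the map $(f,g)\colon(f,g)^{-1}(P)\to P$ is regular.
\end{proposition}

We shall compute the global and the local homology of these sets from the homology of the regions that they bound. For $(a,b)\in P$ we use subscripts to record how $f$ compares with $a$, and then how $g$ compares with $b$. For instance,
\[
A_{<}=\{f<a\},\qquad A_{\leq,\geq}=\{f\leq a,\ g\geq b\},\qquad A_{=,<}=\{f=a,\ g<b\}.
\]

\subsection{Preparatory lemmas}

\begin{lemma}\label{l:contractible}
For every $(a,b)\in P$ the open sets $A_<$, $A_{<,<}$, $A_{<,>}$ and the compact sets $A_\leq$, $A_{\leq,\leq}$, $A_{\leq,\geq}$ are contractible.
\end{lemma}

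\begin{proof}
Four of these sets are intersections of balls and contain the point $\phi^o_{b/2}(x)$. It remains to treat $A_{<,>}$ and $A_{\leq,\geq}$, both of which contain $o$.

Lemma \ref{l:outward} applies to every point of the compact set $K:=\{f\leq a,\ b\leq g\leq4b\}$. Cover $K$ by finitely many of the resulting neighbourhoods $U_1,\ldots,U_k$, with corresponding points $q_1,\ldots,q_k$. Choose continuous functions $\theta_i\geq0$ supported in $U_i$ whose sum is positive on $K$, and define
\[
\psi_i(z):=\phi^{q_i}_{\theta_i(z)}(z),\qquad\psi:=\psi_k\circ\cdots\circ\psi_1.
\]
Scaling the functions $\theta_i$ gives a homotopy from the identity to $\psi$ through maps that do not decrease $g$. These maps preserve $A_<$ and $A_\leq$ by (S), since $f(q_i)<r\leq a$. For $z\in K$, the first map $\psi_i$ with $\theta_i(z)>0$ strictly increases $g$. Thus $g\circ\psi-g$ is bounded below on $K$ by a positive constant. It follows that some iterate of $\psi$ deforms each of $A_{<,>}$ and $A_{\leq,\geq}$, within itself, into $\{g\geq4b\}$.

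To finish, we contract towards $o$. Suppose that $f(z)\leq a$ and $g(z)\geq4b$, and that some $w\in[z,o]$ has $g(w)\leq b$. Then $d(z,w)\geq3b$, so $f(w)\leq a-3b<r-b$. This contradicts $f(w)\geq r-g(w)$. Hence $g>b$ along $[z,o]$, while $f$ decreases along it.
\end{proof}

We need the local computation to be uniform in the parameter, and for this we introduce some terminology. Fix a point $y\in M$ and a point $p_0$ of a metric space of parameters. A \emph{system} consists of abelian groups $G(s,p)$, for $s>0$ and all parameters $p$, together with compatible maps $G(s,p)\to G(s',p)$ for $s'<s$. We call it \emph{null} if for every $s$ there is $s'<s$ such that this map is zero for all $p$ sufficiently close to $p_0$. Subsystems, quotients and extensions of null systems are null. Thus we may use exact sequences modulo null systems in the usual way.

A family $A=(A_p)$ of locally closed subsets of $M$ gives systems
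\[
\cH_i(A):=\big(H_i(A_p\cap B(y,s))\big)_{s,p}.
\]
We say that $A$ is \emph{negligible} if all of them are null. Given classes $c_p\in H_k(A_p)$, their restrictions define a map from the constant system $\Z$ to $\cH_k(A)$. We say that $A$ has \emph{type~$k$} with respect to these classes if this map has null kernel and cokernel, and $\cH_i(A)$ is null for $i\neq k$.

\begin{lemma}\label{l:local}
Let $u_p\colon M\to\R$ be $1$-Lipschitz functions such that the sets $\{u_p\leq0\}$ are compact, $u_p(y)$ is continuous in $p$, and $u_{p_0}(y)=0$. Assume that there are $q\in M$ and $c,\rho\in(0,1]$ such that
\begin{equation}\label{eq:descent}
u_p(\phi_t^q(z))\leq u_p(z)-ct\qquad\text{for all $p$, all $z\in\cB(y,\rho)$ and all $t\in[0,\rho]$.}
\end{equation}
Then the family $F_p:=\{u_p\leq0\}$ is negligible, and the family $O_p:=\{u_p<0\}$ has type $n$ with respect to the fundamental classes.
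\end{lemma}

\begin{proof}
Let $s\leq\rho$ and $s':=cs/10$, and consider any $p$ with $|u_p(y)|<s'$. In both parts we use the homotopy $\phi_t:=\phi_t^q$ for $0\leq t\leq s/2$.

The restriction $H_*(F_p\cap B(y,s))\to H_*(F_p\cap B(y,s'))$ is induced by the inclusion of compact pairs
\[
\big(F_p\cap\cB(y,s),\,F_p\cap S(y,s)\big)\longrightarrow\big(F_p,\,F_p\setminus B(y,s')\big).
\]
For $z\in F_p\cap\cB(y,s)$ we have $u_p(\phi_t(z))\leq-ct$. If $\phi_t(z)\in B(y,s')$, then also $u_p(\phi_t(z))>-2s'$, so $t<s/5$ and $d(y,z)<s$. Thus $\phi_t$ is a homotopy of maps of pairs, and $\phi_{s/2}$ takes values in $F_p\setminus B(y,s')$. By (H2) the restriction is zero.

The same homotopy moves $O_p\cap B(y,s')$, within $O_p\cap B(y,s)$, into the ball $B(\phi_{s/2}(y),s')$. On this ball $u_p<2s'-cs/2<0$, so it is a contractible subset of $O_p\cap B(y,s)$. Hence $O_p\cap B(y,s)$ is non-empty, and the inclusion of $O_p\cap B(y,s')$ into it is null-homotopic. The second claim now follows from (H3).
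\end{proof}

\begin{lemma}\label{l:recognise}
Let $Y\subseteq M$, and let $\pi$ be a continuous map from $Y$ to a metric space, whose fibres $T_p$ are compact and have the homology of $S^2$. Let $c_p\in H_2(T_p)$. Assume that for every $y\in Y$, with $p_0=\pi(y)$, the family $(T_p)$ has type $2$ with respect to $(c_p)$. Then each $T_p$ is homeomorphic to $S^2$, and $\pi$ is regular.
\end{lemma}

\begin{proof}
For $p=p_0$, the direct limit of a null system as $s\to0$ is zero. So by (H4) each $T_p$ is a closed surface oriented by $c_p$, and its homology shows that it is a sphere.

Fix $y$ and $s$. Since the kernel of $\Z\to\cH_2(T)$ is null, the set $T_p\cap B(y,s)$ is non-empty for $p$ close to $p_0$. Thus $\pi$ is open. By (H3), applied to the surfaces $T_p$, there is $s'<s$ such that for $p$ close to $p_0$ the restriction
\[
H^j(T_p\cap B(y,s))\to H^j(T_p\cap B(y,s'))
\]
is zero for $j=1$ and takes values in constant functions for $j=0$. After decreasing $s'$, this holds for all fibres that meet $B(y,s')$.

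The case $j=0$ gives the required paths. The first singular homology group of an open subset of $S^2$ is free abelian, so the case $j=1$ shows that each Jordan curve in $T_p\cap B(y,s')$ is null-homologous in $T_p\cap B(y,s)$. Such a curve cannot have points of $T_p\setminus B(y,s)$ on both of its sides, so it bounds a disc in $T_p\cap B(y,s)$. The fundamental group of a connected open subset of $S^2$ is normally generated by Jordan curves, and the claim about loops follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:slices}}

\begin{proof}
Write $T:=A_{=,=}$. We apply (H1) to the following five decompositions, in each of which the first part is closed and the second one is open:
\begin{align}
A_<&=A_{<,\leq}\sqcup A_{<,>},\label{eq:d1}\\
A_{\leq,\leq}&=A_{=,\leq}\sqcup A_{<,\leq},\label{eq:d2}\\
A_\leq&=A_{\leq,\geq}\sqcup A_{\leq,<},\label{eq:d3}\\
A_{\leq,<}&=A_{=,<}\sqcup A_{<,<},\label{eq:d4}\\
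A_{=,\leq}&=T\sqcup A_{=,<}.\label{eq:d5}
\end{align}
The boundary maps of \eqref{eq:d4} and \eqref{eq:d5} define a class $\partial\partial[A_{<,<}]\in H_2(T)$ for each parameter in $P$. We check the hypotheses of Lemma \ref{l:recognise} for these classes.

\smallskip
\textsc{Global homology.}
We use Lemma \ref{l:contractible}. By (H3), the restriction from $A_<$ to $A_{<,>}$ is an isomorphism, so $H_*(A_{<,\leq})=0$ by \eqref{eq:d1}. By \eqref{eq:d2}, the set $A_{=,\leq}$ has the homology of a point. By \eqref{eq:d3} and (H2) we have $H_*(A_{\leq,<})=0$. The homology of $A_{<,<}$ is $\Z$ concentrated in degree $4$, so by \eqref{eq:d4} the homology of $A_{=,<}$ is $\Z$ concentrated in degree $3$. Finally, by \eqref{eq:d5} the set $T$ has the homology of $S^2$.

\smallskip
\textsc{Local homology.}
Let $y$ be a point with $p_0:=(f(y),g(y))\in P$, and regard our sets as families indexed by $p=(a,b)\in P$. If $v$ is one of the functions $f,g$ and $v(q)<v(y)$, then (S) gives
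\[
v(\phi^q_t(z))\leq v(z)-t\,\frac{v(z)-v(q)}{d(z,q)}\qquad\text{for }0\leq t\leq d(z,q).
\]
Thus, near $y$, the function $v$ decreases at a definite rate along $\phi^q$. It follows that \eqref{eq:descent} holds, for suitable $c$ and $\rho$, in each of the following cases:
\begin{itemize}
\item $u_p=f-a$, with $q=o$;
\item $u_p=\max(f-a,\,g-b)$, with $q=\phi^o_{g(y)/2}(x)$;
\item $u_p=\max(f-a,\,b-g)$, with $q$ given by Lemma \ref{l:outward}.
\end{itemize}
By Lemma \ref{l:local}, the families $A_\leq$, $A_{\leq,\leq}$, $A_{\leq,\geq}$ are negligible, and the families $A_<$, $A_{<,<}$, $A_{<,>}$ have type $4$ with respect to the fundamental classes.

Restriction preserves fundamental classes, so $A_{<,\leq}$ is negligible by \eqref{eq:d1}. Then $A_{=,\leq}$ is negligible by \eqref{eq:d2}, and $A_{\leq,<}$ is negligible by \eqref{eq:d3}. By \eqref{eq:d4} and \eqref{eq:d5}, both boundary maps
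\[
\cH_{i+2}(A_{<,<})\to\cH_{i+1}(A_{=,<})\to\cH_i(T)
\]
have null kernels and cokernels. Hence $T$ has type $2$ with respect to $\partial\partial[A_{<,<}]$, and Lemma~\ref{l:recognise} finishes the proof.
\end{proof}

\section{Simple connectivity at infinity}\label{s:infinity}

In this section we prove the following theorem.

\begin{theorem}[Theorem \ref{t:euclidintro}]\label{t:euclid}
Let $M$ be a complete metric space that admits a conical bicombing. If $M$ is a topological manifold of dimension $n\leq4$, then $M$ is homeomorphic to $\R^n$.
\end{theorem}

In the two lemmas below, $M$ is a $4$-manifold with a proper metric and a good bicombing. As before $f=d(o,\cdot\,)$, and we put $M_r:=\{f>r\}$ for $r\geq0$.

\begin{lemma}\label{l:vankampen}
Let $r>0$ and $x\in S(o,r)$. Then $M_r\cap B(x,s)$ is simply connected for all sufficiently small $s>0$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{s:slices} and take $s\leq\epsilon$. The punctured ball $B(x,s)\setminus\{x\}$ is the union of the open sets
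\[
U:=M_r\cap B(x,s)\qquad\text{and}\qquad V:=\{0<g<s,\ f<r+\delta g\}.
\]
Their intersection is the full preimage of the open triangle $\{0<b<s,\ r<a<r+\delta b\}$ under the proper map $(f,g)$. By Proposition \ref{p:slices} and Theorem \ref{t:smale}, the set $U\cap V$ is simply connected.

The ball $B(x,s)$ is a contractible $4$-manifold, so it stays simply connected after removing a point. As $U\cup V$ and $U\cap V$ are connected, so are $U$ and $V$. The van Kampen Theorem now gives $\pi_1(U)*\pi_1(V)=1$, hence $\pi_1(U)=1$.
\end{proof}

\begin{lemma}\label{l:complement}
The set $M_R$ is simply connected for every $R>0$.
\end{lemma}

\begin{proof}
The manifold $M$ and its closed balls are contractible, so all of the sets $M_r$ are connected by Alexander duality.

\medskip\noindent
\textbf{Claim.} \emph{For every $r>0$ there is $r'\in(0,r)$ such that $\pi_1(M_r)\to\pi_1(M_{r'})$ is injective.}

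\smallskip\noindent
Let $\Lambda:=\pi_1(M_r)$, and view the universal cover of $M_r$ as a principal $\Lambda$-bundle $E$. Cover the closed set $\{f\geq r\}$ by open balls $B_i$ such that each $B_i\cap M_r$ is simply connected. This is possible by Lemma \ref{l:vankampen}. Trivialise $E$ over the sets $B_i\cap M_r$. The transition functions are locally constant maps $B_i\cap B_j\cap M_r\to\Lambda$. Small balls around the points of $S(o,r)$ meet $M_r$ in non-empty connected sets, so these maps extend uniquely to locally constant maps on $B_i\cap B_j\cap\{f\geq r\}$. The extensions satisfy the cocycle condition, by density. Thus $E$ extends to a principal $\Lambda$-bundle over $\{f\geq r\}$.

A classifying map of this bundle takes values in a CW complex, so it extends to an open neighbourhood of $\{f\geq r\}$ in $M$. The complement of this neighbourhood is a compact subset of $B(o,r)$. Therefore $E$ extends to a covering of $M_{r'}$ for some $r'\in(0,r)$. A loop in $M_r$ that is null-homotopic in $M_{r'}$ lifts to a loop in $E$, and so it is null-homotopic in $M_r$. This proves the claim.

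\medskip
Let $r_0$ be the infimum of those $r\in[0,R]$ for which $\pi_1(M_R)\to\pi_1(M_r)$ is injective. By compactness, a null-homotopy in $M_{r_0}$ takes place in $M_r$ for some $r>r_0$, so the infimum is attained. The claim then forces $r_0=0$. Hence $\pi_1(M_R)$ embeds in $\pi_1(M\setminus\{o\})$, which is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:euclid}]
The space $M$ is complete, locally compact and geodesic, so it is proper by the Hopf--Rinow Theorem. By Theorem \ref{t:basso} it admits a good bicombing. In particular it is contractible, which settles the case $n\leq2$.

Let $n=3$. For $a>0$ apply (H1) to the decomposition $\{f\leq a\}=\{f=a\}\sqcup\{f<a\}$. Since balls are contractible, $\{f=a\}$ has the homology of $S^2$. By Lemma \ref{l:local} with $u_a=f-a$ and $q=o$, the family $\{f=a\}$ has type $2$ at every point of $M\setminus\{o\}$, with respect to the boundaries of the fundamental classes. By Lemma \ref{l:recognise} and Theorem \ref{t:dh}, the map $f\colon M\setminus\{o\}\to(0,\infty)$ is a trivial $S^2$-bundle. Thus $M$ is the open cone over $S^2$.

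Let $n=4$. By Lemma \ref{l:complement}, the manifold $M$ is simply connected at infinity. A contractible $4$-manifold with this property is homeomorphic to $\R^4$, by a theorem of Freedman \cite[Corollary 1.2]{Fre82}.
\end{proof}

\begin{remark}
In Lemma \ref{l:vankampen} it is essential that a punctured ball is simply connected, and the theorem fails for homology $4$-manifolds. Indeed, give a flag triangulation of the Poincar\'e homology sphere the all-right spherical metric. The Euclidean cone over it is a CAT(0) homology $4$-manifold that is not simply connected at infinity.
\end{remark}

\section{Metric spheres and the boundary}\label{s:spheres}

For a good bicombing $\sigma$ and $0<r<R$, let
\[
\pi^R_r\colon S(o,R)\to S(o,r)
\]
be the restriction of $\phi^o_{R-r}$. When $\sigma$ is consistent, reversible and conical, the boundary $\partial_\sigma M$ is the inverse limit of the spheres around $o$ along these maps; see \cite[Section 5]{DL15} and \cite[Section 2]{Dan25}.

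\begin{theorem}[Theorem \ref{t:spheresintro}]\label{t:spheres}
Let $M$ be a $4$-manifold with a complete metric that admits a conical bicombing $\sigma$. Then every metric sphere of positive radius in $M$ is homeomorphic to $S^3$. If $\sigma$ is consistent and reversible, then $\partial_\sigma M$ is homeomorphic to $S^3$ as well.
\end{theorem}

For the second statement we quote three more results. Recall that a compact subset of a $3$-manifold is \emph{cellular} if it is the intersection of a sequence of closed $3$-cells, each contained in the interior of the previous one.
\begin{enumerate}[(a)]
\item If all fibres of a map between closed orientable $3$-manifolds have the integral \v{C}ech cohomology of a point, then all but finitely many of them are cellular \cite{McM70,Wri72}.
\item A proper map between $3$-manifolds with cellular fibres can be approximated arbitrarily closely, in the majorant topology, by homeomorphisms \cite{Arm71,Sie72}.
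\item If the bonding maps of an inverse sequence of copies of a compact metric space are uniform limits of homeomorphisms, then the inverse limit is homeomorphic to that space \cite{Bro60}.
\end{enumerate}

\begin{proof}
As before, $M$ is proper and has a good bicombing. If $\sigma$ is consistent and reversible, we take $\sigma$ itself. Let $o\in M$ and $r>0$ be arbitrary, and put $S:=S(o,r)$.

Let $x\in S$, and use the notation of Section \ref{s:slices}. By Proposition \ref{p:slices}, restricted to the parameters with $a=r$, the proper map
\[
g\colon(S\cap B(x,\epsilon))\setminus\{x\}\to(0,\epsilon)
\]
is regular and has fibres $S^2$. By Theorem \ref{t:dh} it is a trivial bundle, so $S\cap B(x,\epsilon)$ is the open cone over $S^2$. Thus $S$ is a closed $3$-manifold.

The map $z\mapsto\phi^o_{f(z)-r}(z)$ retracts $\{f\geq r\}$ onto $S$. It sends the connected set $M_r$ onto $S$ by Lemma \ref{l:extend}, so $S$ is connected. Pull back the universal cover of $S$ along this retraction. The resulting covering has a section over $M_r$, by Lemma \ref{l:complement}. This section extends continuously over $S$, since small balls around the points of $S$ meet $M_r$ in non-empty connected sets. Hence $S$ is simply connected, and $S\cong S^3$ by Perelman's solution of the Poincar\'e Conjecture \cite{MT07}.

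\medskip
Now let $R>r$ and $x\in S$. We show that $F:=(\pi^R_r)^{-1}(x)$ has the \v{C}ech cohomology of a point. The compact set
\[
Z:=\{z\in\cB(o,R):x\in[o,z]\}
\]
contains $[z,x]$ for each $z\in Z$, so it is contractible. The open sets $B(o,R)$ and $B(o,R)\setminus Z$ contain $[z,o]$ for each of their points $z$, so they are contractible too. By Poincar\'e duality, the inclusion of the second one in the first induces an isomorphism on cohomology with compact supports. Therefore this cohomology vanishes for $Z\cap B(o,R)=Z\setminus F$, and so $\check H^*(F)\cong\check H^*(Z)$, as required.

By (a), there is an open $3$-cell $D\subseteq S$ around $x$ such that all fibres over $D\setminus\{x\}$ are cellular. By (b), the preimage of $D\setminus\{x\}$ is homeomorphic to $S^2\times\R$, with one end approaching $F$. So $F$ is the intersection of a nested sequence of compact regions in $S(o,R)\cong S^3$ bounded by disjoint bicollared $2$-spheres. These regions are $3$-cells by the generalised Schoenflies Theorem, so $F$ is cellular. As $x$ was arbitrary, (b) shows that $\pi^R_r$ is a uniform limit of homeomorphisms. By (c) we conclude that $\partial_\sigma M\cong S^3$.
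\end{proof}

\section{Problems and open questions}\label{s:open}

We end with some questions that the arguments above do not answer.

\begin{enumerate}[label=Q\arabic*.]
\item Is a compact $4$-manifold with boundary that admits a conical bicombing homeomorphic to the $4$-ball?

Geodesics need not extend past boundary points, so the proof of Lemma \ref{l:outward} does not apply there.

\item Does Theorem \ref{t:euclid} hold for proper spaces with a continuous, consistent, reversible bicombing that satisfies only (S)? Does it hold for all proper uniquely geodesic $4$-manifolds, as it does in dimension three \cite{Rol68}?

\item In the setting of Theorem \ref{t:spheres}, are the closed metric balls, and the compactification $M\cup\partial_\sigma M$, homeomorphic to the $4$-ball?

\item Let $X$ be a proper homology manifold with a conical bicombing. Is the set of non-manifold points of $X$ discrete?

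For Busemann spaces this is proved in \cite{FG25}.
\end{enumerate}

\end{document}
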